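\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ks}{\mathfrak{ks}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\SR}{\mathrm{SR}}
\newcommand{\Wd}{W^{\mathrm{disk}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

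\begin{document}

\title[Open invariants of toric manifolds]{Open Gromov--Witten invariants and\\ the inverse mirror map for all toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the genus zero open Gromov--Witten invariants of a Lagrangian torus fiber, as defined by Fukaya--Oh--Ohta--Ono, for every projective or semi-projective toric manifold. Bulk insertions are allowed, and no positivity of the first Chern class is assumed. The invariants are the coefficients of the inverse of the equivariant mirror map, and they are given by an explicit hypergeometric recursion. This extends the conjecture of Chan--Lau--Leung from the Calabi--Yau case to all toric manifolds. For projective toric manifolds we also show that the disk potential is the expansion of the equivariant first Chern class in Seidel elements, and that it converges.
\end{abstract}

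\maketitle
\tableofcontents

\section{Introduction}

In the approach of Strominger, Yau and Zaslow \cite{SYZ}, the mirror of a manifold $X$ is obtained by dualizing a Lagrangian torus fibration and correcting the result by counts of holomorphic disks. For a toric manifold the corrections are collected in the \emph{disk potential}, the generating function of the open Gromov--Witten invariants of a torus fiber $L$. Fukaya, Oh, Ohta and Ono \cite{FOOO1,FOOO2} defined these invariants for all projective toric manifolds by means of torus-invariant perturbations, and showed that they do not depend on the perturbation.

For Fano manifolds the potential was computed by Cho and Oh \cite{CO}. Chan, Lau and Leung \cite{CLL} conjectured that for toric Calabi--Yau manifolds the invariants are the Taylor coefficients of the inverse mirror map. This was proved in \cite{CLT,CCLT}, and the analogous statement for projective toric manifolds with nef anticanonical class was proved in \cite{CLLT}.

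All these results assume $c_1(X)\geq0$. If $X$ contains a curve of negative Chern number, then disks of arbitrarily large Maslov index contribute, with sphere bubbles attached. The moduli spaces acquire boundaries, and the comparison with closed curves used in those papers is no longer available. To our knowledge there has been no formula for the invariants in this situation. The purpose of this paper is to give one for every toric manifold.

We first set up some notation. Let $X$ be a semi-projective toric manifold of dimension $n$ with a torus fixed point. This class contains the projective toric manifolds and the semi-projective toric Calabi--Yau manifolds. Let $\Sigma$ be the fan, $v_1,\dots,v_m$ its primitive ray generators, $D_1,\dots,D_m$ the toric divisors and $\TT$ the compact torus. We identify a cone with its set of rays.

A class $\beta\in H_2(X,L)$ is determined by the numbers $\beta^j=\beta\cdot D_j$, so $H_2(X,L)=\Z^m$. Its Maslov index is $2|\beta|$, where $|\beta|=\sum_j\beta^j$. Let $\NE\subset H_2(X,\Z)$ be the set of lattice points of the Mori cone, and let $K\subset\Z^m_{\geq0}$ be the set of vectors whose support is a cone of $\Sigma$. The class of a stable disk can be written uniquely as
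\[
\beta=k(\beta)+d(\beta),\qquad k(\beta)\in K,\quad d(\beta)\in\NE .
\]
We write $z^\beta=\prod_jz_j^{\beta^j}$, and $Q^d=z^d$ for $d\in\NE$.

For each cone $I$ with $|I|\geq2$, let $b_I$ be a formal variable and let $D_I=\bigcap_{j\in I}D_j$. For a multi-index $p=(p_I)$, let $n(\beta;p)\in\Q$ be the open Gromov--Witten invariant with $p_I$ interior marked points constrained to $D_I$, and put $n_\beta=n(\beta;0)$. The disk potential and the Hori--Vafa potential are
\[
\Wd=\sum_{\beta,p}n(\beta;p)\,z^\beta\,\frac{b^p}{p!},\qquad W_0=z_1+\dots+z_m .
\]
They lie in the ring $\cS$ of formal sums $\sum_{d,p}Q^db^pf_{d,p}$, where each $f_{d,p}$ is a finite linear combination of the $z^k$, $k\in K$. We write $\cS\{\hbar\}$ for the same ring with the $f_{d,p}$ allowed to be polynomial in $\hbar$. The symbol $\equiv$ means equality of the terms with $(d,p)=(0,0)$.

We also write $D_j$ and $D_I=\prod_{j\in I}D_j$ for the classes in $H^*_\TT(X)$, and we put $b=\sum_Ib_ID_I$. Define a map $\cJ$, linear over $Q$, $b_I$ and $\hbar^{\pm1}$, by
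\begin{equation}\label{eq:J}
\cJ(z^\beta)=\sum_{d\in H_2(X,\Z)}Q^d\prod_{j=1}^m
\frac{\prod_{c\leq0}(D_j+c\hbar)}{\prod_{c\leq d^j-\beta^j}(D_j+c\hbar)} .
\end{equation}
The right-hand side is expanded at $\hbar=\infty$. The series $\cJ(1)$ is Givental's $I$-function.

\begin{theorem}\label{thm:main}
Let $X$ be any semi-projective toric manifold as above. There is a unique $\cW\in\cS\{\hbar\}$ with $\cW\equiv W_0$ and
\begin{equation}\label{eq:norm}
\cJ\bigl(e^{(\cW-W_0)/\hbar}\bigr)=1+\frac{b}{\hbar}+O(\hbar^{-2}),
\end{equation}
and the disk potential of $X$ is
\[
\Wd=\cW|_{\hbar=0}.
\]
\end{theorem}

Equation \eqref{eq:norm} is solved one coefficient at a time by finite linear algebra, so it computes every invariant $n(\beta;p)$. It says that the equivariant mirror map sends $\Wd$ to the point $b$. The equality is exact, and involves no change of the coordinates $z_j$. When $c_1(X)\geq0$ and $b=0$ it reduces to the formula conjectured in \cite{CLL}; see Section~\ref{sec:nef}.

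The invariants can also be expressed through closed Gromov--Witten theory. Let $QH_\TT(X)$ be the equivariant quantum cohomology at the point $b$. For $k\in K$, let $S_k\in QH_\TT(X)$ be the Seidel element of the cocharacter $\sum_jk^jv_j$, normalized as in \cite{Iri1} so that $S_k\equiv\prod_jD_j^{k^j}$. Put $\theta_j=z_j\,\partial/\partial z_j$.

\begin{theorem}\label{thm:seidel}
Let $X$ be projective. There is a ring isomorphism $\ks_\TT:QH_\TT(X)\to\cS$, linear over $Q$ and the $b_I$, with
\[
\ks_\TT(D_j)=\theta_j\Wd,\qquad \ks_\TT(D_I)=\frac{\partial\Wd}{\partial b_I},\qquad \ks_\TT(S_k)=z^k .
\]
In particular, at $b=0$,
\[
c_1^\TT(X)=\sum_\beta n_\beta\,Q^{d(\beta)}S_{k(\beta)} .
\]
\end{theorem}

\begin{corollary}\label{cor:conv}
Let $X$ be projective, with K\"ahler class $\omega$. There is a constant $C$ such that $|n_\beta|\leq C^{\omega(d(\beta))}$ for all $\beta$. Hence the disk potential converges near the large radius limit.
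\end{corollary}

We now outline the proof. The Kodaira--Spencer map of \cite{FOOO3} identifies quantum cohomology with the Jacobian ring of $\Wd$. This only sees $\Wd$ along its critical locus. To move that locus, we apply the same theorem to toric bundles with fiber $X$ over $(\PP^r)^n$, twisted by an integer $l$. The potential of such a bundle contains new and unknown terms that mix the fiber and base variables. However, these terms do not depend on $l$, while the base coordinates of a critical point are of order $1/l$. So the unknown terms disappear as $l\to\infty$. What remains is a system of Hamilton--Jacobi equations for $\Wd$, one for each relation in $QH_\TT(X)$. This system has at most one solution, and the mirror theorem shows that $\cW|_{\hbar=0}$ is a solution.

\begin{remark}
Several ingredients come from earlier work. Toric bundles over $\PP^1$ were used to study disk potentials in \cite{GI} and \cite{CLLT}. Gonz\'alez and Iritani \cite{GI} predicted, from a conjectural degeneration formula, that the Kodaira--Spencer map sends Seidel elements to monomials. Borel constructions appear in the equivariant Floer theory of Kim, Lau and Zheng \cite{KLZ}. The view of equivariant quantum cohomology as the ring of functions on the mirror is developed in \cite{Tel,Iri2}. The closed-string side of our argument, including the map $\cJ$ and the infinite-dimensional mirror map, is due to Givental \cite{Giv2}, Iritani \cite{Iri1,Iri2} and Coates--Corti--Iritani--Tseng \cite{CCIT1,CCIT2}. Woodward and Xu \cite{WX} gave another approach to the nef case through vortices. The new steps here are the limit $l\to\infty$ and the uniqueness argument of Section~\ref{sec:ks}.

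We use the main theorem of \cite{FOOO3} and the toric mirror theorem as stated in Theorems~\ref{thm:fooo} and~\ref{thm:mirror}. The construction of the virtual perturbations enters only in Lemma~\ref{lem:local}.
\end{remark}

\noindent\textbf{Example: $X=\mathbb{F}_3$.} The rays are $v_1=(1,0)$, $v_2=(0,1)$, $v_3=(-1,3)$ and $v_4=(0,-1)$. The curve $D_2$ has Chern number $-1$. Let $q=z_1z_3/z_2^3$ be its Novikov variable. Modulo $q^3$ and the Novikov variable of the fiber class, Theorem~\ref{thm:main} gives, at $b=0$,
\begin{equation}\label{eq:F3}
\begin{split}
\Wd={}&z_1+z_2+z_3+z_4+q\bigl(3z_2^2+2z_2(z_1+z_3)\bigr)\\
&+q^2\Bigl(\tfrac{21}{4}z_2^3+\tfrac{15}{4}z_2^2(z_1+z_3)+\tfrac12z_2(z_1^2+z_3^2)\Bigr).
\end{split}
\end{equation}
So the integrality observed in \cite{CLL} for Calabi--Yau manifolds fails once curves of negative Chern number are present. \hfill$\square$

\medskip
Section~\ref{sec:open} recalls the invariants and the Kodaira--Spencer map. Section~\ref{sec:ks} derives the Hamilton--Jacobi equations and shows that they determine the potential. Section~\ref{sec:mirror} solves them and proves Theorems~\ref{thm:main} and~\ref{thm:seidel}. Section~\ref{sec:cons} treats convergence and examples.

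\section{Open Gromov--Witten invariants of toric manifolds}\label{sec:open}

\subsection{Disk classes and coefficient rings}

The boundary of $\beta$ is $\partial\beta=\sum_j\beta^jv_j$, and $H_2(X,\Z)$ is the kernel of $\partial$. We use the standard fact that the Mori cone is generated by the classes $d$ for which $\{j:d^j<0\}$ is a cone of $\Sigma$.

Let $\mathbb{M}=\Z_{\geq0}^m+\NE$. It contains the class of every stable disk. If $k'\in\Z^m_{\geq0}$, there is a unique $k\in K$ with $\partial k=\partial k'$, and $k'-k\in\NE$ by the fact just quoted. This gives the decomposition $\beta=k(\beta)+d(\beta)$ on $\mathbb{M}$, and it defines the product $z^\beta z^{\beta'}=z^{\beta+\beta'}$ in $\cS$.

Let $R$ be the ring of formal series in the monomials $Q^db^p$, and $\fm$ its maximal ideal. For a vector space $V$, let $V\hot R$ be the space of such series with coefficients in $V$. Reduction modulo $\fm$ means taking the term with $(d,p)=(0,0)$. The reduction of $\cS$ is the Stanley--Reisner ring $\SR$, which has the basis $z^k$, $k\in K$. The map $z_j\mapsto D_j$ is an isomorphism $\SR\cong H^*_\TT(X)$. We grade $\cS\{\hbar\}$ by
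\[
\deg z^\beta=|\beta|,\qquad \deg b_I=1-|I|,\qquad\deg\hbar=1 .
\]

We use one index $A$ for both the rays $j$ and the cones $I$. Put $\partial_j=\theta_j$ and $\partial_I=\partial/\partial b_I$. Note that $\theta_j$ also acts on Novikov variables: $\theta_jQ^d=d^jQ^d$.

Choose a K\"ahler class $\omega$ and write $\omega(d)=\sum_ja_jd^j$ with $a_j>0$. Choose also numbers $e_I>0$. We take the $a_j$ and $e_I$ linearly independent over $\Q$. The \emph{energy} of $z^\beta b^p$ is $\sum_ja_j\beta^j+\sum_Ie_Ip_I$. Distinct monomials have distinct energies, and only finitely many have energy below a given bound.

\subsection{The invariants}

Let $X$ be projective. We recall the definition from \cite[\S11]{FOOO1} and \cite[\S6]{FOOO2}. Consider stable disks in the class $\beta$ with one boundary marked point and, for each $I$, with $p_I$ interior marked points mapped to $D_I$. Their moduli space has a $\TT$-equivariant Kuranishi structure of virtual dimension $n+2(\deg(z^\beta b^p)-1)$. It is perturbed by $\TT$-invariant multisections, chosen inductively to be compatible with disk bubbling and with forgetting boundary marked points.

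The torus acts freely on the perturbed spaces, so those of dimension less than $n$ are empty. It follows that in dimension $n$ the perturbed space is a cycle. The number $n(\beta;p)$ is the degree of its evaluation map to $L$, and it is set to zero in other dimensions. The same dimension count, applied to one-parameter families, shows that $n(\beta;p)$ is independent of the choices; see \cite[Lemma 11.7]{FOOO1} and \cite[\S6]{FOOO2}. The basic classes $\beta_j$, with $z^{\beta_j}=z_j$, have $n_{\beta_j}=1$. Thus $\Wd$ is homogeneous of degree one, and $\Wd\equiv W_0$.

\begin{lemma}\label{lem:local}
Let $Y$ be a projective toric manifold, $f$ an effective nef toric divisor on $Y$, and $U$ the complement of its support. Let $f\cdot\beta=0$, and let $p$ involve only cones of $U$.
\begin{enumerate}
\item The number $n(\beta;p)$ depends only on the toric manifold $U$ and on $(\beta,p)$. We denote it by $n^U(\beta;p)$.
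\item If $U=X\times\C^r$ with $X$ projective, then $n^U((\gamma,0);p)=n^X(\gamma;p)$ for every disk class $\gamma$ of $X$ and every $p$ involving only cones of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every component of a stable disk has non-negative intersection with $f$. In the class $\beta$, each component therefore has intersection zero. Such a disk component misses the support of $f$, and such a sphere either misses it or lies in it. The curve is connected and meets $L$, so it lies in $U$. The same holds in every class that occurs in a splitting of $\beta$.

Hence all the moduli spaces that enter the inductive definition of $n(\beta;p)$ are compact spaces of maps to $U$. Their Kuranishi charts, multisections and orientations are built from these maps, the complex structure of $U$, the torus action, the invariant spin structure of $L$, and auxiliary choices. Any two fibers $L$ differ by an element of the complex torus. So a system of choices made for one compactification of $U$ is also one for any other. Since the invariant does not depend on the choices, (1) follows.

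(2) A disk in the class $(\gamma,0)$ has constant projection to $\C^r$. The moduli space is thus the product of the one for $X$ with the torus $(S^1)^r$. In the directions of $\C^r$ the linearized operator is the $\bar\partial$-operator on a trivial bundle with a constant real boundary condition. It is surjective, and its kernel is the tangent space of $(S^1)^r$. So we may use the obstruction bundles and multisections pulled back from $X$. The evaluation map is then the product of the one for $X$ with the identity of $(S^1)^r$.
\end{proof}

Every semi-projective $X$ occurs as such an open set $U$. Indeed, embed $X$ as an open toric subset of a projective toric manifold $\bar X$. The support $|\Sigma|$ is a convex cone; let $\nu_1,\dots,\nu_s$ be integral generators of its dual cone. The convex function
\begin{equation}\label{eq:f}
f(v)=\max\bigl(0,-\langle\nu_1,v\rangle,\dots,-\langle\nu_s,v\rangle\bigr)
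\end{equation}
vanishes exactly on $|\Sigma|$. After toric blow-ups outside $X$ it is linear on the cones of $\bar X$. Then $\sum_jf(v_j)D_j$ is nef and has support $\bar X\setminus X$. The invariants of $X$ are the numbers $n^X(\beta;p)$ of Lemma~\ref{lem:local}. For Calabi--Yau $X$ and $p=0$ they are the invariants of \cite{CLL}.

\subsection{The Kodaira--Spencer map}

Let $\Lambda_0$ be the Novikov ring of series $\sum c_iT^{\lambda_i}$ with $c_i\in\C$ and $0\leq\lambda_i\to\infty$. Let $Y$ be a projective toric manifold with K\"ahler class $\omega$. Write $\cS_\omega(Y)$ for the ring of all formal sums $\sum_{k\in K}c_kz^k$ with $c_k\in\Lambda_0$, multiplied according to the rule $Q^d=T^{\omega(d)}$. It carries the topology of $T$-adic convergence of each coefficient.

\begin{theorem}[Fukaya--Oh--Ohta--Ono {\cite[Theorem 1.1.1]{FOOO3}}]\label{thm:fooo}
Specialize $Q^d=T^{\omega(d)}$, and specialize each $b_I$ to zero or to a positive power of $T$. Let $QH(Y;\Lambda_0)$ be the non-equivariant quantum cohomology at the point $\sum_Ib_ID_I$. Let $\mathrm{Jac}$ be the quotient of $\cS_\omega(Y)$ by the closed ideal generated by the elements
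\[
\sum_j\langle\nu,v_j\rangle\,\theta_j\Wd,\qquad \nu\text{ a character of the torus}.
\]
Then there is an isomorphism of $\Lambda_0$-algebras $\ks:QH(Y;\Lambda_0)\to\mathrm{Jac}$ with $\ks(D_A)=[\partial_A\Wd]$.
\end{theorem}

In \cite{FOOO3} the element $\ks(D_j)$ is defined by an interior insertion of $D_j$. It equals $[\theta_j\Wd]$ by the divisor axiom of \cite{FOOO2}. We only need that $\ks$ is a ring homomorphism.

\section{The equivariant Kodaira--Spencer map}\label{sec:ks}

Throughout this section $X$ is projective.

\subsection{Quantum relations}

Let $\star$ be the equivariant quantum product at the point $b$ on $QH_\TT(X)=H^*_\TT(X)\hot R$. It reduces to the cup product modulo $\fm$. Hence $QH_\TT(X)$ is topologically generated over $R$ by $D_1,\dots,D_m$.

Put $\cP=\C[x_A]\hot R$. A \emph{quantum relation} is an element $\cR$ of the kernel of the surjective homomorphism $\cP\to QH_\TT(X)$, $x_A\mapsto D_A$.

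\begin{definition}
An element $W\in\cS$ \emph{solves the quantum relations} if $\cR(\partial_AW)=0$ in $\cS$ for every quantum relation $\cR$.
\end{definition}

This is a system of first order differential equations for $W$.

\begin{theorem}\label{thm:HJ}
The disk potential solves the quantum relations.
\end{theorem}

\subsection{Twisted toric bundles}

Fix integers $r\geq n$ and $l\geq1$, and a basis $\epsilon_1,\dots,\epsilon_n$ of the lattice $N$ of $\Sigma$. Let $\eta_{\alpha,i}$, with $1\leq\alpha\leq n$ and $1\leq i\leq r$, be the standard basis of $\Z^{nr}$. In $N\oplus\Z^{nr}$ consider the vectors
\[
(v_j,0),\qquad u_{\alpha,i}=(0,\eta_{\alpha,i})\quad(1\leq i\leq r),\qquad u_{\alpha,0}=\Bigl(-l\epsilon_\alpha,\,-\sum_i\eta_{\alpha,i}\Bigr).
\]
Call a set of pairs $(\alpha,i)$ \emph{affine} if, for each $\alpha$, it omits at least one $i\in\{0,\dots,r\}$. Let $Y_l$ be the toric manifold whose cones are spanned by a cone of $\Sigma$ together with an affine set of vectors $u_{\alpha,i}$.

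The manifold $Y_l$ is projective. It is the bundle with fiber $X$ associated with a principal torus bundle over $B=(\PP^r)^n$. There is thus a ring homomorphism $H_\TT^*(X)\to H^*(Y_l)$, which sends $D_A$ to the toric subvariety of $Y_l$ with the same index. It is injective in degrees at most $2r$, so these subvarieties are linearly independent in cohomology. The divisor of $u_{\alpha,i}$ represents the pull-back $H_\alpha$ of the hyperplane class of the $\alpha$-th factor of $B$.

We write a disk class of $Y_l$ as $(\gamma,\rho)\in\Z^m\oplus\Z^{n(r+1)}$, and its monomial as $z^\gamma s^\rho$. We call $\rho$ affine if its support is.

\begin{lemma}\label{lem:bundle}
\leavevmode
\begin{enumerate}
\item Let $(\gamma,\rho)$ lie in the monoid $\mathbb{M}$ of $Y_l$. Then $\rho\geq0$. If $\rho$ is affine, then $\gamma$ lies in the monoid of $X$, and $d(\gamma,\rho)$ is the fiber class $d(\gamma)$. Otherwise $d(\gamma,\rho)$ has non-zero degree over $B$.
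\item Let $\rho$ be affine, and let $p$ involve only cones of $\Sigma$. Then $n^{Y_l}((\gamma,\rho);p)$ does not depend on $l$. For $\rho=0$ it equals $n^X(\gamma;p)$.
\item The map $H^*_\TT(X)\to H^*(Y_l)$ respects the quantum products at $b$ and at its image, modulo the curve classes of non-zero degree over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $(\gamma,\rho)=(k,\rho')+d$, where $k\in K$, $\rho'\geq0$ is affine, and $d$ is in the Mori cone of $Y_l$. Then $\rho_{\alpha,i}=\rho'_{\alpha,i}+H_\alpha\cdot d$, and $H_\alpha\cdot d\geq0$. So $\rho$ is affine exactly when all $H_\alpha\cdot d$ vanish, that is, when $d$ lies in the Mori cone of the fiber.

(2) For each $\alpha$ choose $i_\alpha$ with $\rho_{\alpha,i_\alpha}=0$. Let $f$ be the sum of the divisors of the $u_{\alpha,i_\alpha}$. It is nef, and its intersection with $(\gamma,\rho)$ is zero. The remaining $u_{\alpha,i}$ and the $\epsilon_\alpha$ form a basis of the lattice. So the complement of $f$ is isomorphic to $X\times\C^{nr}$ as a toric manifold, with the same labeling of the divisors for all $l$. Now apply Lemma~\ref{lem:local}.

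(3) A stable map of degree zero over $B$ lies in a fiber. The moduli space of such maps to $Y_l$ is therefore the bundle over $B$ associated with the moduli space for $X$, and its virtual class is induced by the equivariant virtual class. Push-forward by an evaluation map commutes with this base change. This is the usual description of equivariant Gromov--Witten invariants \cite{Giv1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:HJ}}

Fix a quantum relation $\cR$ and a number $E>0$. Let $C$ be the quotient of $\cS$ by the monomials of energy at least $E$. It is a finite-dimensional local $\C$-algebra; let $\fn$ be its maximal ideal. It suffices to show that $\cR(\partial_A\Wd)$ vanishes in $C$. Choose $r\geq n$ with $\fn^{r+1}=0$.

\medskip\noindent\emph{Step 1. The potential of the bundle.}
Every $\rho\geq0$ with $|\rho|\leq r$ is affine. Put
\[
F=\sum_{|\rho|\leq r}\ \sum_{\gamma,p}n^{Y_l}((\gamma,\rho);p)\,z^\gamma\frac{b^p}{p!}\,s^\rho\ \in\ \cS[s],
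\]
where $p$ involves only cones of $\Sigma$. By Lemma~\ref{lem:bundle}(2), $F$ is independent of $l$, and $F|_{s=0}=\Wd$.

Let $F_A(s)$ and $h_{\alpha,i}(s)$ be the images in $C[s]$ of $\partial_AF$ and of $s_{\alpha,i}\,\partial F/\partial s_{\alpha,i}$. With $\epsilon_\alpha^*$ the dual basis, put
\[
G_\alpha(s)=\sum_j\langle\epsilon_\alpha^*,v_j\rangle F_j(s).
\]
Only terms with $\gamma\neq0$ contribute to $G_\alpha$, so its coefficients lie in $\fn$. Since $F$ has degree one, its only terms with $\gamma=0$ and $p=0$ are the $s_{\alpha,i}$, and these have coefficient $1$. Hence
\[
h_{\alpha,i}(s)=s_{\alpha,i}\bigl(1+g_{\alpha,i}(s)\bigr),
\]
where the coefficients of $g_{\alpha,i}$ lie in $\fn$.

\medskip\noindent\emph{Step 2. A critical point.}
Let $t$ be a variable, and consider the equations
\begin{equation}\label{eq:crit}
h_{\alpha,i}(s)=t\,G_\alpha(s)\qquad(1\leq\alpha\leq n,\ 0\leq i\leq r).
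\end{equation}
They say that $s$ is fixed by the map $s_{\alpha,i}\mapsto tG_\alpha(s)-s_{\alpha,i}g_{\alpha,i}(s)$. This map has coefficients in $\fn$, so it is a contraction for the $\fn$-adic filtration of $C[t]$. Its iterates starting from $s=0$ therefore stabilize. We obtain a solution $s(t)$ of \eqref{eq:crit} with entries in $t\,\fn[t]$.

\medskip\noindent\emph{Step 3. Evaluation at the critical point.}
Fix $l\geq1$. Choose a K\"ahler class $\omega'$ on $Y_l$ which restricts to $\omega$ on the fiber. After adding a large multiple of $\sum_\alpha H_\alpha$, we may assume that every effective class of non-zero degree over $B$ has area at least $E$. Specialize $b_I=T^{e_I}$ for the cones of $\Sigma$, and set the other bulk variables of $Y_l$ to zero.

Give $T^cz^k$ the energy $c+\sum_ja_jk^j$, and let $C'$ be the quotient of $\cS_\omega(X)$ by the terms of energy at least $E$. The specialization $C\to C'$ is injective, because $\omega(d)+\sum_Ie_Ip_I$ determines $(d,p)$. Define a $\Lambda_0$-linear map
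\[
\psi:\cS_{\omega'}(Y_l)\to C',\qquad z^ks^\rho\mapsto z^k\prod_{\alpha,i}s_{\alpha,i}(1/l)^{\rho_{\alpha,i}}\qquad(k\in K,\ \rho\text{ affine}).
\]
Only finitely many of these monomials have non-zero image, and $T^E=0$ in $C'$. So $\psi$ is well defined and has open kernel.

The map $\psi$ is a ring homomorphism. To see this, take two monomials with base exponents $\rho$ and $\rho'$. If $\rho+\rho'$ is affine, their product is computed as in $X$, by Lemma~\ref{lem:bundle}(1). If it is not, their product is divisible by $T^E$, and so has image zero. The product of their images is then zero as well, since $|\rho+\rho'|\geq r+1$ and $\fn^{r+1}=0$.

For the same reasons, $\psi$ kills every term of the potential of $Y_l$ with $|\rho|>r$. It therefore sends the derivatives of that potential to the values of $F_A$ and $h_{\alpha,i}$ at $s(1/l)$. Reading off the rays of $Y_l$, we find that the generators of the ideal in Theorem~\ref{thm:fooo} are sent to the values at $s(1/l)$ of
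\[
h_{\alpha,i}-h_{\alpha,0}\qquad\text{and}\qquad G_\alpha-l\,h_{\alpha,0}.
\]
These vanish by \eqref{eq:crit} with $t=1/l$. Composing $\psi$ with $\ks$, we obtain a ring homomorphism
\[
QH(Y_l;\Lambda_0)\to C',\qquad D_A\mapsto F_A(s(1/l)).
\]

\medskip\noindent\emph{Step 4. The limit $l\to\infty$.}
By Lemma~\ref{lem:bundle}(3) and the choice of $\omega'$, the classes $D_A$ satisfy the relation $\cR$ in $QH(Y_l;\Lambda_0)$ modulo $T^E$. Hence the polynomial
\[
\cR\bigl(F_A(s(t))\bigr)\in C[t]
\]
vanishes at $t=1/l$. This polynomial does not depend on $l$, and $l$ was arbitrary. So it is zero. Now put $t=0$. Since $s(0)=0$, and $F_A(0)$ is the image of $\partial_A\Wd$, we get $\cR(\partial_A\Wd)=0$ in $C$. \qed

\subsection{Uniqueness}

\begin{prop}\label{prop:unique}
At most one $W\in\cS$ with $W\equiv W_0$ solves the quantum relations.
\end{prop}

\begin{proof}
Suppose that $W$ and $W'$ are different solutions. Order the monomials $Q^db^p$ by energy, and write
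\[
W'-W=Q^db^p\,\varepsilon+(\text{later terms}),\qquad 0\neq\varepsilon\in\SR,\quad(d,p)\neq(0,0).
\]
Each $\theta_j(W'-W)$ then has no terms earlier than $Q^db^p$.

Suppose that $p_I>0$ for some $I$. Since the divisors generate $QH_\TT(X)$, there is a quantum relation $x_I-P(x_1,\dots,x_m)$. It shows that $\partial_I(W'-W)$ has no terms earlier than $Q^db^p$. But it contains the earlier term $p_IQ^d(b^p/b_I)\,\varepsilon$. This is a contradiction.

So $p=0$ and $d\neq0$. Let $\sigma$ be a maximal cone. The $v_i$ with $i\in\sigma$ are linearly independent, so $d^j\neq0$ for some $j\notin\sigma$. The product $D_j\prod_{i\in\sigma}D_i$ vanishes classically. Hence there is a quantum relation
\[
x_j\prod_{i\in\sigma}x_i-P(x_1,\dots,x_m),\qquad P\equiv0 .
\]
Apply it to $W'$ and to $W$, subtract, and take the coefficient of $Q^d$. The term $P$ does not contribute, and we obtain in $\SR$
\[
\sum_{c\,\in\,\sigma\cup\{j\}}\bigl(d^c\varepsilon+\theta_c\varepsilon\bigr)\prod_{i\,\in\,(\sigma\cup\{j\})\setminus\{c\}}z_i=0 .
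\]
Set $z_i=0$ for all $i\notin\sigma$, and denote this restriction by $|_\sigma$. Only the summand $c=j$ survives, and $(\theta_j\varepsilon)|_\sigma=0$. So $d^j\,\varepsilon|_\sigma\prod_{i\in\sigma}z_i=0$ in a polynomial ring, and $\varepsilon|_\sigma=0$. This holds for every $\sigma$, so $\varepsilon=0$, which is again a contradiction.
\end{proof}

\section{The inverse mirror map}\label{sec:mirror}

\subsection{The normalization condition}

In this subsection $X$ is semi-projective. Write
\[
\Gamma(x;e)=\frac{\prod_{c\leq0}(x+c\hbar)}{\prod_{c\leq e}(x+c\hbar)},
\]
so that $\cJ(z^\beta)=\sum_dQ^d\prod_j\Gamma(D_j;d^j-\beta^j)$. Shifting $d$ shows that $\cJ(z^{\beta+d})=Q^d\cJ(z^\beta)$.

If $e<0$, then $\Gamma(x;e)$ is divisible by $x$. So for $k\in K$ the term of index $d$ in $\cJ(z^k)$ vanishes unless $\{j:d^j<k^j\}$ is a cone, and this forces $d\in\NE$. The term with $d=0$ is
\[
\cJ_0(z^k)=\prod_j\prod_{c=0}^{k^j-1}(D_j-c\hbar).
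\]
The map $\cJ_0:\SR[\hbar]\to H^*_\TT(X)[\hbar]$ is bijective, because it is triangular and reduces to $z_j\mapsto D_j$ at $\hbar=0$.

\begin{lemma}\label{lem:rec}
Equation \eqref{eq:norm} has a unique solution $\cW\equiv W_0$ in $\cS\{\hbar\}$. It is homogeneous of degree one.
\end{lemma}

\begin{proof}
The equation holds modulo $\fm$. Let $\varepsilon\in\SR[\hbar]$ be the coefficient of $Q^db^p$ in $\cW$, where $(d,p)\neq(0,0)$. The coefficient of $Q^db^p$ on the left of \eqref{eq:norm} is $\hbar^{-1}\cJ_0(\varepsilon)$ plus a Laurent series in $\hbar^{-1}$ determined by the earlier coefficients of $\cW$. The equation prescribes the part of this sum that lies in $\hbar^{-1}H^*_\TT(X)[\hbar]$. Since $\cJ_0$ is bijective, exactly one $\varepsilon$ satisfies it. Homogeneity follows by induction, because $\cJ$ preserves degrees when $\deg D_j=1$.
\end{proof}

For any $V\in\cS\{\hbar\}$ with $V\equiv W_0$, put $\cJ_V(g)=\cJ\bigl(g\,e^{(V-W_0)/\hbar}\bigr)$. The identity $\Gamma(x;e-1)=(x+e\hbar)\Gamma(x;e)$ gives
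\[
(D_j+\hbar\theta_j)\cJ(z^\beta)=\cJ\bigl((z_j+\hbar\theta_j)z^\beta\bigr).
\]
Since $z_j=\theta_jW_0$, it follows that
\begin{equation}\label{eq:parts}
\begin{split}
(D_j+\hbar\theta_j)\,\cJ_V(g)&=\cJ_V\bigl((\theta_jV+\hbar\theta_j)g\bigr),\\
\hbar\partial_I\,\cJ_V(g)&=\cJ_V\bigl((\partial_IV+\hbar\partial_I)g\bigr).
\end{split}
\end{equation}

\subsection{The mirror theorem}

Let $X$ be projective. For $\tau\in H^*_\TT(X)\hot R$ with $\tau\equiv0$, let $M(\tau)$ be the fundamental solution of the equivariant quantum connection:
\[
M(\tau)\phi=\phi+\sum_{(d,e)\neq(0,0)}\frac{Q^d}{e!}\sum_\mu\Bigl\langle\phi,\tau,\dots,\tau,\frac{\phi^\mu}{\hbar-\psi}\Bigr\rangle^\TT_{0,e+2,d}\phi_\mu .
\]
Here $\{\phi_\mu\}$ and $\{\phi^\mu\}$ are dual bases over $H^*_\TT(\mathrm{pt})$. We have $M(\tau)=\mathrm{id}+O(\hbar^{-1})$ and $M(\tau)1=1+\tau/\hbar+O(\hbar^{-2})$. The quantum differential equation and the divisor equation \cite{Giv1} give
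\begin{equation}\label{eq:qde}
\begin{split}
(D_j+\hbar\theta_j)\circ M(b)&=M(b)\circ(D_j\star{}+\hbar\theta_j),\\
\hbar\partial_I\circ M(b)&=M(b)\circ(D_I\star{}+\hbar\partial_I).
\end{split}
\end{equation}

We use the toric mirror theorem in the following form, due to Iritani \cite{Iri1,Iri2}; see also \cite{Giv2,CCIT1,CCIT2}. In those papers the coefficients of $W$ are independent formal variables, and we have specialized them to elements of $R$.

\begin{theorem}\label{thm:mirror}
For each $W\in\cS$ with $W\equiv W_0$ there is an element $\tau=\tau(W)\equiv0$ such that
\[
\Theta=M(\tau)^{-1}\circ\cJ_W:\ \cS\{\hbar\}\longrightarrow H^*_\TT(X)[\hbar]\hot R
\]
is well defined and bijective. Modulo $\hbar$, one has $\Theta(z^kg)=S_k\star\Theta(g)$, where the Seidel element and the product are taken at $\tau$.
\end{theorem}

The assignment $W\mapsto\tau(W)$ is the \emph{equivariant mirror map}.

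\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:seidel} for projective $X$}

Let $\cW$ be as in Lemma~\ref{lem:rec}. Put
\[
W=\cW|_{\hbar=0},\qquad \Upsilon=e^{(\cW-W)/\hbar}.
\]
Then $\Upsilon$ is a unit of $\cS\{\hbar\}$, and $\cJ_\cW(g)=\cJ_W(\Upsilon g)$. Apply Theorem~\ref{thm:mirror} to $W$. Equation \eqref{eq:norm} becomes
\[
M(\tau)\,\Theta(\Upsilon)=1+b/\hbar+O(\hbar^{-2}).
\]
Each coefficient of $\Theta(\Upsilon)$ is polynomial in $\hbar$, and $M(\tau)=\mathrm{id}+O(\hbar^{-1})$. Comparing non-negative powers of $\hbar$ gives $\Theta(\Upsilon)=1$. Comparing the coefficients of $\hbar^{-1}$ then gives $\tau(W)=b$.

Let $\Theta'=M(b)^{-1}\circ\cJ_\cW$, so that $\Theta'(g)=\Theta(\Upsilon g)$. By \eqref{eq:parts} and \eqref{eq:qde},
\[
\Theta'\bigl((\partial_A\cW+\hbar\partial_A)g\bigr)=(D_A\star{}+\hbar\partial_A)\,\Theta'(g).
\]
Setting $\hbar=0$, we obtain an $R$-linear bijection $\Theta_0:\cS\to QH_\TT(X)$ with
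\begin{equation}\label{eq:Theta0}
\Theta_0(1)=1,\qquad\Theta_0(\partial_AW\cdot g)=D_A\star\Theta_0(g),\qquad\Theta_0(z^kg)=S_k\star\Theta_0(g).
\end{equation}
For a quantum relation $\cR$ it follows that $\Theta_0(\cR(\partial_AW))=\cR(D_A)=0$. So $W$ solves the quantum relations. By Theorem~\ref{thm:HJ}, so does $\Wd$. Proposition~\ref{prop:unique} now gives $\Wd=W$. This proves Theorem~\ref{thm:main} for projective $X$.

By \eqref{eq:Theta0}, $\Theta_0$ is a ring isomorphism. Its inverse is the map $\ks_\TT$ of Theorem~\ref{thm:seidel}. At $b=0$, homogeneity gives
\[
\Wd=\sum_j\theta_j\Wd=\ks_\TT\Bigl(\sum_jD_j\Bigr).
\]
Applying $\Theta_0$ gives the stated formula for $c_1^\TT(X)=\sum_jD_j$. \qed

\begin{remark}
The map $\ks_\TT$ sends the equivariant parameters $\sum_j\langle\nu,v_j\rangle D_j$ to the generators of the Jacobian ideal. The induced map on quotients agrees with $\ks$ on divisors, and so it equals $\ks$. Thus $\ks$ sends the Seidel element of the circle action $v_j$ to $[z_j]$ for every projective toric manifold, as predicted in \cite{GI}.
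\end{remark}

\subsection{The non-compact case}

Let $X$ be semi-projective, and let $\bar X$ and $f$ be as in \eqref{eq:f}. Let $\bar\cJ$ and $\bar\cW$ be the map and the solution for $\bar X$, with $b_I=0$ for $I\notin\Sigma$. For a class $\beta$ in the monoid of $\bar X$ we have $f\cdot\beta=f(\partial\beta)+f\cdot d(\beta)\geq0$. We discard all monomials with $f\cdot\beta>0$, and we restrict cohomology classes from $\bar X$ to $X$.

After restriction, $D_j=0$ for every ray $j$ outside $\Sigma$. So the term of index $d$ in $\bar\cJ(z^\beta)$ vanishes unless $d^j\geq\beta^j$ for all such $j$. In that case $f\cdot d\geq f\cdot\beta$. Hence $\bar\cJ$ is compatible with discarding monomials.

A surviving monomial has the form $Q^{d_0}z^k$, where $f\cdot d_0=0$ and $k$ is supported on a cone of $\Sigma$. The surviving terms of $\bar\cJ(z^k)$ have $d^j=0$ for all rays $j$ outside $\Sigma$. They are exactly the terms of $\cJ(z^k)$.

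The reduction of $\bar\cW$ therefore solves equation \eqref{eq:norm} for $X$, over the possibly larger Novikov ring generated by the $Q^{d_0}$. The proof of Lemma~\ref{lem:rec} gives uniqueness over this ring too. So the reduction of $\bar\cW$ is $\cW$. By the projective case, the coefficients of $\cW|_{\hbar=0}$ are the invariants of $\bar X$ in the classes with $f\cdot\beta=0$. These are the invariants of $X$, and Theorem~\ref{thm:main} is proved. \qed

\section{Convergence and examples}\label{sec:cons}

\subsection{Proof of Corollary \ref{cor:conv}}

Put $b=0$ and $W=\Wd$, and fix a maximal cone $\sigma$. Each $\beta\in\mathbb{M}$ can be written uniquely as $\sum_{i\in\sigma}c_i\beta_i+d$ with $c_i\in\Z$ and $d\in\NE$. This expresses elements of $\cS$ as series in $Q$ whose coefficients are Laurent polynomials in the $z_i$, $i\in\sigma$. In these coordinates put
\[
\lambda_i=z_i\,\frac{\partial W}{\partial z_i}\Big|_{Q}\quad(i\in\sigma),\qquad \pi_j=\theta_jW\quad(j\notin\sigma).
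\]
The $\lambda_i$ are the images under $\ks_\TT$ of the weights of the fixed point $\sigma$. Since $\lambda_i\equiv z_i$, we may use $(\lambda,Q)$ as coordinates.

Then $\ks_\TT$ becomes a character of $QH_\TT(X)$ over the $\lambda_i$, with $D_j\mapsto\pi_j(\lambda,Q)$. At $Q=0$ it is the restriction to the fixed point $\sigma$. When all $\lambda_i\neq0$, this restriction is a direct factor $\C$ of the algebra, so it has a unique deformation in $Q$. The equivariant quantum product is holomorphic for small $(\lambda,Q)$, by \cite{CCIT2}. The implicit function theorem now shows that the $\pi_j$ are holomorphic for $\lambda$ near a small torus $\{|\lambda_i|=\delta\}$ and for small $Q$.

Consider the Legendre transform
\[
u(\lambda,Q)=W-\sum_{i\in\sigma}\lambda_i-\sum_{i\in\sigma}\lambda_i\log(z_i/\lambda_i).
\]
It is a formal series in $Q$ that vanishes at $Q=0$. Let $Q_j$, $j\notin\sigma$, be the Novikov variables dual to the $D_j$. From $dW=\sum_i\lambda_i\,d\log z_i+\sum_j\pi_j\,d\log Q_j$ we get
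\[
du=\sum_{j\notin\sigma}\pi_j\,d\log Q_j-\sum_{i\in\sigma}\log(z_i/\lambda_i)\,d\lambda_i .
\]
So the coefficient of $Q^d$ in $u$ is that of $\pi_j$ divided by $d^j$, for any $j\notin\sigma$ with $d^j\neq0$. Hence $u$ is holomorphic in the same region.

For small $Q$, the map $z_i=\lambda_i\exp(-\partial u/\partial\lambda_i)$ is close to the identity, and so it is invertible near the torus. Therefore
\[
W=u+\sum_i\lambda_i-\sum_i\lambda_i\,\frac{\partial u}{\partial\lambda_i}
\]
is holomorphic for $z$ near $\{|z_i|=\delta\}$ and for small $Q$. If $\partial\beta\in\sigma$, then $n_\beta$ is the coefficient of $z^{k(\beta)}Q^{d(\beta)}$ in this function. The Cauchy estimates give $|n_\beta|\leq C_0\,\delta^{-|k(\beta)|}C_1^{\omega(d(\beta))}$. Finally, $|k(\beta)|=1-c_1(d(\beta))$ whenever $n_\beta\neq0$, we have $n_{\beta_j}=1$, and there are only finitely many cones. This proves the bound. \qed

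\subsection{Manifolds with $c_1\geq0$}\label{sec:nef}

We check that Theorem~\ref{thm:main} contains the known results. Let $c_1(X)$ be nef and $b=0$. We look for a solution of the form $\cW=\sum_j(1+\delta_j)z_j$, where the $\delta_j$ are series in the $Q^d$ with $c_1(d)=0$. The binomial theorem gives
\[
\cJ\bigl(e^{(\cW-W_0)/\hbar}\bigr)=\prod_j(1+\delta_j)^{D_j/\hbar}\cdot\cJ(1)\big|_{Q=\check Q},\qquad \check Q^d=Q^d\prod_j(1+\delta_j)^{d^j}.
\]
Moreover $\cJ(1)=1-\hbar^{-1}\sum_jg_j(Q)D_j+O(\hbar^{-2})$, where
\[
g_j(Q)=\sum_d\frac{(-1)^{d^j}(-d^j-1)!}{\prod_{i\neq j}d^i!}\,Q^d .
\]
The sum runs over the $d$ with $c_1(d)=0$, $d^j<0$, and $d^i\geq0$ for $i\neq j$. So \eqref{eq:norm} holds exactly when
\[
1+\delta_j=\exp g_j(\check Q),\qquad\text{and then}\qquad Q^d=\check Q^d\exp\Bigl(-\sum_jd^jg_j(\check Q)\Bigr).
\]
The second equation is the classical mirror map, and $Q\mapsto\check Q$ is its inverse. For Calabi--Yau $X$ this is the formula conjectured in \cite{CLL} and proved in \cite{CCLT}. For projective $X$ it is the main theorem of \cite{CLLT}.

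\subsection{The surface $\mathbb{F}_3$}

We derive \eqref{eq:F3}. The class of $D_2$ is $(1,-3,1,0)$, and it spans an extremal ray of the Mori cone. So we may work modulo the other Novikov variable. Write $\cW=W_0+q\varepsilon_1+q^2\varepsilon_2+\cdots$. The coefficient of $q$ in $\cJ(1)$ is
\[
\frac{D_2(D_2-\hbar)(D_2-2\hbar)}{(D_1+\hbar)(D_3+\hbar)}
=2D_2-\frac{3D_2^2+2D_2(D_1+D_3)}{\hbar}+O(\hbar^{-2}).
\]
Since $\cJ_0(z_2^2)=D_2^2-\hbar D_2$, we find
\[
\varepsilon_1=3z_2^2+2z_2(z_1+z_3)+\hbar z_2 .
\]

At order $q^2$ there are three known contributions, from $\cJ(1)$, from $\cJ(q\varepsilon_1)/\hbar$ and from $\cJ(q^2\varepsilon_1^2)/2\hbar^2$. All of them are divisible by $D_2$. Put $D_3=0$ and take the coefficient of $\hbar^{-1}$. In the basis $D_2^3$, $D_1D_2^2$, $D_1^2D_2$ the three contributions are
\[
\bigl(-\tfrac{225}{4},-\tfrac{411}{4},-\tfrac{105}{2}\bigr),\qquad(75,117,54),\qquad(-24,-18,-2).
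\]
Their sum is $-(\frac{21}{4},\frac{15}{4},\frac12)$. Together with the symmetry that exchanges $z_1$ and $z_3$, this gives \eqref{eq:F3}.

Auroux \cite{Aur} counted disks in $\mathbb{F}_3$ after deforming the complex structure. That perturbation is not torus-invariant, and it gives the correction $q(2z_2^2+z_1z_2)$. Our first order term differs from his by $qz_2(z_1+z_2+2z_3)$. Modulo the fiber class, this is $qz_2\sum_j\langle\nu,v_j\rangle z_j$ with $\nu=(1,1)$. So to this order the two potentials differ by a change of coordinates, as one expects.

\subsection{Point insertions in $\PP^2$}

Let $b=b_{12}D_1D_2$ be a multiple of a fixed point, and work modulo $Q$. Then $x_{12}-x_1x_2$ is a quantum relation, and Theorem~\ref{thm:HJ} gives
\[
\frac{\partial\Wd}{\partial b_{12}}=\theta_1\Wd\cdot\theta_2\Wd .
\]
This is the equation for the exponential generating function of labeled bipartite trees, with $b_{12}$ marking the edges: cutting an edge leaves two rooted trees. The complete bipartite graph on $a+c$ vertices has $a^{c-1}c^{a-1}$ spanning trees. So for $a,c\geq1$ the invariant of the class $a\beta_1+c\beta_2$ with $a+c-1$ point insertions is
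\[
\frac{(a+c-1)!}{a!\,c!}\;a^{c-1}c^{a-1}.
\]

\begin{thebibliography}{99}

\bibitem{Aur} D. Auroux, \emph{Special Lagrangian fibrations, wall-crossing, and mirror symmetry}, Surveys in Differential Geometry XIII, Int. Press, 2009.

\bibitem{CCLT} K. Chan, C.-H. Cho, S.-C. Lau and H.-H. Tseng, \emph{Gross fibrations, SYZ mirror symmetry, and open Gromov--Witten invariants for toric Calabi--Yau orbifolds}, J. Differential Geom. 103 (2016).

\bibitem{CLL} K. Chan, S.-C. Lau and N. C. Leung, \emph{SYZ mirror symmetry for toric Calabi--Yau manifolds}, J. Differential Geom. 90 (2012); arXiv:1006.3830.

\bibitem{CLLT} K. Chan, S.-C. Lau, N. C. Leung and H.-H. Tseng, \emph{Open Gromov--Witten invariants, mirror maps, and Seidel representations for toric manifolds}, Duke Math. J. 166 (2017).

\bibitem{CLT} K. Chan, S.-C. Lau and H.-H. Tseng, \emph{Enumerative meaning of mirror maps for toric Calabi--Yau manifolds}, Adv. Math. 244 (2013).

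\bibitem{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem{CCIT1} T. Coates, A. Corti, H. Iritani and H.-H. Tseng, \emph{A mirror theorem for toric stacks}, Compos. Math. 151 (2015).

\bibitem{CCIT2} T. Coates, A. Corti, H. Iritani and H.-H. Tseng, \emph{Hodge-theoretic mirror symmetry for toric stacks}, J. Differential Geom. 114 (2020).

\bibitem{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. 151 (2010).

\bibitem{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds II: bulk deformations}, Selecta Math. 17 (2011).

\bibitem{FOOO3} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory and mirror symmetry on compact toric manifolds}, Ast\'erisque 376 (2016).

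\bibitem{Giv1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996), no. 13.

\bibitem{Giv2} A. Givental, \emph{A mirror theorem for toric complete intersections}, in Topological field theory, primitive forms and related topics, Progr. Math. 160, Birkh\"auser, 1998.

\bibitem{GI} E. Gonz\'alez and H. Iritani, \emph{Seidel elements and potential functions of holomorphic disc counting}, Tohoku Math. J. 69 (2017).

\bibitem{Iri1} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem{Iri2} H. Iritani, \emph{A mirror construction for the big equivariant quantum cohomology of toric manifolds}, Math. Ann. 368 (2017).

\bibitem{KLZ} Y. Kim, S.-C. Lau and X. Zheng, \emph{$T$-equivariant disc potential and SYZ mirror construction}, Adv. Math. 430 (2023).

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).

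\bibitem{Tel} C. Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem{WX} C. Woodward and G. Xu, \emph{An open quantum Kirwan map}, preprint (2018).

\end{thebibliography}

\end{document}
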